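# Polynomial generators for the algebra of multizeta values of a curve of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the projective line over a finite field it has been proved that Thakur's multizeta values span an algebra that is graded by weight [2], has known dimensions [3, 9], and is polynomial [11]. In positive genus there are identities and conjectures [4, 12], some nonvanishing results [13], and a theory in depth one for elliptic curves [7]. The structure of the algebra has remained unknown. In this note I determine it for every curve with a rational point at infinity. The algebra is graded by weight, its relations are defined over the Hilbert class field, and it is free polynomial. The generators are $\lambda$-operations applied to Lyndon words, as in Hazewinkel's theorem on quasisymmetric functions [8].

**MSCS**: 11M32, 11J93, 11G09, 05E05

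**Key words and key phrases**: multizeta value, function field, quasisymmetric function, $\lambda$-ring, Adams operator, Lyndon word, Mahler's method.

**Générateurs polynomiaux pour l'algèbre des valeurs multizêta d'une courbe de genre quelconque.**

**Résumé.** Nous montrons que les valeurs multizêta d'une courbe sur un corps fini, munie d'un point rationnel à l'infini, engendrent une algèbre de polynômes graduée par le poids.

**Version française abrégée**

Les valeurs multizêta tronquées sont des fonctions quasisymétriques en les sommes $x_d=\sum 1/a$, où $a$ parcourt les éléments unitaires de degré $d$. La sommation par parties les ramène à des mots sur un alphabet stable par la puissance $p$-ième. Un mot est dit élémentaire s'il n'est pas la puissance $p$-ième d'un autre.

*Théorème.* Le nombre $\zeta(q-1)$ et les limites des $\lambda_{p^i}(\alpha)$, où $i\ge0$ et $\alpha$ est un mot de Lyndon élémentaire, sont algébriquement indépendants et engendrent l'algèbre des valeurs multizêta.

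## 0. Introduction.

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbf F_q$, of characteristic $p$, with a rational point $\infty$. Let $K$ be its function field, $A$ the ring of functions regular away from $\infty$, and $\pi\in K$ a uniformizer at $\infty$. Let $\mathbf C_\infty$ be a completed algebraic closure of $K_\infty=\mathbf F_q((\pi))$, and $k$ the algebraic closure of $K$ in it. Call $a\in A$ monic of degree $d$ if $a=\pi^{-d}(1+O(\pi))$. Thakur's multizeta values [17] are

$$\zeta(s_1,\dots,s_r)=\sum_{d_1>\dots>d_r\ge0}S_{d_1}(s_1)\cdots S_{d_r}(s_r),\qquad S_d(s)=\sum_{a\text{ monic},\ \deg a=d}a^{-s}.\tag{0.1}$$

The weight is $|s|=s_1+\dots+s_r$. Let $\mathcal Z_n$ be the $k$-span of the values of weight $n$, with $\mathcal Z_0=k$. Then $\mathcal Z=\sum\mathcal Z_n$ is an algebra [18].

Is this sum direct, as Goncharov conjectured for the classical values? Is $\mathcal Z$ polynomial? In class number one, is an algebraic quotient $\zeta(s)/\zeta(|s|)$ rational, as conjectured in [12]? As far as I know all three questions are open for $g>0$. Theorem 4.1 answers them affirmatively. For $g=0$ it recovers the grading and the polynomiality proved in [2, 11], without using them.

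The starting point is that (0.1) is a quasisymmetric function of the numbers $S_d(1)$, so the method of [8] applies. In characteristic $p$, products of Lyndon words fail to produce the $p$-fold concatenation of a Lyndon word. The $\lambda$-operations supply it, and the Adams operator $\mathbf f_p$ identifies the superfluous generators.

## 1. Multizeta values as quasisymmetric functions.

Sequences are indexed by $d\ge0$ and multiplied termwise. Put $(\sigma a)_d=a_{d+1}$, $\delta=\sigma-1$ and $(\Sigma a)_d=a_0+\dots+a_{d-1}$. The *word* whose letters are the sequences $b_1,\dots,b_r$ is the sequence

$$[b_1,\dots,b_r]_d=\sum_{d>d_1>\dots>d_r\ge0}(b_1)_{d_1}\cdots(b_r)_{d_r}.\tag{1.1}$$

The empty word is 1. If $\alpha$ has first letter $b$, and $\alpha'$ is the rest of $\alpha$, then $\delta\alpha=b\alpha'$. A subscript $\infty$ denotes the limit in $\mathbf C_\infty$.

Write $S(s)=(S_d(s))_d$ and $x=S(1)$. The words $M_s=[x^{s_1},\dots,x^{s_r}]$ are monomial quasisymmetric functions of the $x_d$. Let $U_n$ be the $k$-span of those with $|s|=n$. Then $U_mU_n\subset U_{m+n}$, so $U=\sum U_n$ is a ring. Its elements converge because $x_d\to0$.

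Let $A_{<d}$ be the space of elements of degree less than $d$, and

$$\exp_d(t)=t\prod_{0\ne b\in A_{<d}}(1-t/b)=\sum_i(\varepsilon_i)_d\,t^{q^i}.$$

This polynomial is $\mathbf F_q$-linear, and $1/\exp_d(t)=\sum_{b\in A_{<d}}1/(t+b)$. If $a$ is monic of degree $d$, it follows that $x_d=1/\exp_d(a)$ and

$$\sum_{s\ge1}S_d(s)t^{s-1}=\frac{x_d}{1-x_d\exp_d(t)},\qquad \exp_{d+1}=\exp_d-x_d^{q-1}\exp_d^q.\tag{1.2}$$

If there is no such $a$, then $x_d=0$ and (1.2) still holds.

1.3. *Lemma.* We have $\varepsilon_i\in U_{q^i-1}$, and $\mathcal Z_n$ is the set of limits of elements of $U_n$.

By (1.2), $\varepsilon_i=-\Sigma(x^{q-1}\varepsilon_{i-1}^q)$ for $i\geq1$, which gives the first statement. Also by (1.2),

$$S(s)=x^s+\sum_{0<j<s}x^jP_{s,j},\tag{1.4}$$

where $P_{s,j}$ is a polynomial of weight $s-j$ in the $\varepsilon_i$. By induction on $r$, the word $[S(s_1),\dots,S(s_r)]$ is $M_s$ plus a combination of $M_{s'}$ with $s'$ lexicographically smaller and of the same weight. So these words also span $U_n$.

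Put $z=[x^{q-1}]=-\varepsilon_1$. Then $z_\infty=\zeta(q-1)$. Note that $\zeta(n)\equiv1\pmod\pi$ for all $n$.

## 2. Closed forms.

Let $J$ be the Jacobian of $X$ and $\xi\in X(K)$ the generic point. Let $\xi_i$ be its Frobenius twists, so that $a(\xi_i)=a^{q^i}$. The series $v=-\sum_{i\ge0}(\xi_i-\infty)$ converges in $J(K_\infty)$, and the twists of $v$ satisfy

$$v_{i+1}-v_i=\xi_i-\infty.\tag{2.1}$$

Thus $v$ lies over $\xi-\infty$ under the Lang isogeny, and $H=K(v)\subset K_\infty$ is the Hilbert class field of $A$ [16, Ch. VI]. Its degree over $K$ is the class number. The principal primes of $A$, of which there are infinitely many, split completely in it.

Replacing $\pi$ by a variable $u$ gives a copy $H_u\subset\mathbf F_q((u))$ of $H$. Form the composita $F_0=H\cdot H_u\subset H((u))$ and $F=k\cdot H_u\subset k((u))$. They consist of convergent Laurent series. If $Y/\mathbf F_q$ is the curve with function field $H$, they are the function fields of $Y_H$ and $Y_k$. Let $\mathbf F$ be the perfect closure of $F$.

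For $r\in\mathbf F$ and $d$ large, put $r_d=r(u_d)$, where $u_d=\pi^{q^{d-g}}$. The copy of $h\in H$ takes the value $h^{q^{d-g}}$. So $r_d\in k$ is the value of $r$ at $y_{d-g}$, where $y_m$ is the $m$-th twist of the generic point of $Y$. These points are distinct.

Say that two sequences have the same *germ* if they agree for large $d$. Then $\mathbf F$ is a field of germs, on which $\sigma$ is the automorphism $u\mapsto u^q$. The germ $x$ is invertible. The *closed forms* of weight $n\in\mathbf Z$ are the elements of $\mathcal C_n=x^n\mathbf F$.

2.2. *Lemma.* There is a $\rho\in F_0$, of order $q$ at $u=0$, with $\sigma x=\rho x$. Moreover $\varepsilon_j\in\mathcal C_{q^j-1}$ for all $j$.

Let $d\ge2g$ and $m=d-g=\dim A_{<d}$. Moore determinants do not vanish, so evaluation at $\xi_1,\dots,\xi_m$ is a bijection $A_{<d}\otimes K\to K^m$. Hence there is a unique monic $G_d\in A\otimes K$ of degree $d$ that vanishes at these points. The $K$-linear extension of $\exp_d$ is

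$$G\mapsto\sum_{i=0}^m(\varepsilon_i)_d\,G(\xi_i).\tag{2.3}$$

It kills $A_{<d}\otimes K$, and it is $1/x_d$ on monic functions of degree $d$. Therefore $G_d(\xi)=1/x_d$.

Write $\operatorname{div}G_d=\xi_1+\dots+\xi_m+W_d-d\infty$. The divisor $W_d$ is effective of degree $g$, avoids $\xi$ and $\infty$, and is the only effective divisor in its class. Let a superscript $(j)$ denote the $j$-th Frobenius twist of the coefficients. For fixed $j$,

$$\operatorname{div}(G_{d+1}/G_d)=\xi_{m+1}-\infty+W_{d+1}-W_d,$$
$$\operatorname{div}(G_{d-j}^{(j)}/G_d)=j\infty-\xi_1-\dots-\xi_j+W_{d-j}^{(j)}-W_d.$$

By (2.1), the classes of $W_{d+1}-g\infty$ and $W_{d-j}^{(j)}-g\infty$ are $v_1-v_{m+2}$ and $v_{j+1}-v_{m+1}$. These classes, and the point $\xi_{m+1}$, are the values at $y_m$ of morphisms from $Y_H$ that do not depend on $m$. By semicontinuity the classes contain a unique effective divisor over a dense open part of $Y_H$, and it varies algebraically there.

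So each of the two displayed divisors is, for large $m$, the specialization at $y_m$ of one principal divisor on $X_{F_0}$. The monic function with that divisor specializes to the corresponding quotient for almost all $m$. It has no pole at $\xi$. Evaluating at $\xi$ shows that $x_d/x_{d+1}$ and $x_dG^{(j)}_{d-j}(\xi)$ are given by elements of $F_0$.

This produces $\rho$, and it follows that $\sigma\mathcal C_n=\mathcal C_n$. For $a$ monic of degree $d$ we have $|1/x_d|=|a|\prod_{0\ne b\in A_{<d}}|a/b|$. Hence $|x_{d+1}/x_d|=|\pi|^{q^{m+1}}$, so $\rho$ has order $q$.

Finally let $j\ge1$ and apply (2.3) to $G_{d-j}^{(j)}$:

$$\sum_{i=0}^j(\varepsilon_i)_d\,\bigl(G_{d-j}^{(j-i)}(\xi)\bigr)^{q^i}=0.$$

The coefficient of $\varepsilon_i$ lies in $\mathcal C_{-q^i}$, and for $i=j$ it is $x_{d-j}^{-q^j}$. Induction on $j$ gives the last statement.

2.4. *Lemma.* The sum over $n\in\mathbf Z$ of the spaces of germs $\sum_j\mathcal C_jU_{n-j}$ is direct. A sequence in $\sum_{j\ge0}x^jU_{n-j}$ with zero germ is zero.

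Let $P$ be a monic generator of a principal prime, of degree $N$, and put $x_d=0$ for $d<0$. Separating off the multiples of $P$ in the sum $x_d$ gives

$$Px_d\equiv x_{d-N}\pmod P\qquad(d<2N).$$

Hence $P^{j+|s|}(x^jM_s)_{N+e}\equiv(x^jM_s)_e$ for $0\le e<N$ and $j\ge0$.

Let $f$ be a finite sum of terms $rx^jM_s$, $r\in\mathbf F$, with zero germ. After multiplying by a power of $x$ we may assume all $j\ge0$. Let $n$ be the largest value of $j+|s|$, and $f^{\rm top}$ the sum of the terms attaining it.

Write a $p$-power of each $r$ as a quotient of elements of $k\otimes H_u$. Fix $e\geq g$ such that no denominator vanishes at $u_e$. Since $P$ splits in $H$, we have $h^{q^N}\equiv h$ for $h\in H$ integral above $P$. So for almost all $P$ we have $r_{N+e}\equiv r_e$ at a place of $k$ above $P$, and there

$$0=P^nf_{N+e}\equiv f^{\rm top}_e.$$

This holds for infinitely many $P$, so $f_e^{\rm top}=0$. That proves the first statement. If the $r$ are constants, every $e\ge0$ is allowed, which proves the second.

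In particular $\mathcal C=\bigoplus\mathcal C_n=\mathbf F[x,x^{-1}]$ is a Laurent polynomial ring, and a constant germ of nonzero weight is zero. Define the finite-dimensional spaces

$$V_n=U_n\cap\mathcal C_n,\qquad B_n=\Bigl(\sum_{j\ge1}x^jU_{n-j}\Bigr)\cap\mathcal C_n,\tag{2.5}$$

and put $V=\bigoplus_{n\ge0}V_n$ and $B=\bigoplus_{n\ge1}B_n$. Then $V$ is a ring, and $VB$, $BB$ and $\delta V$ lie in $B$. Also $\Sigma(B_nU_m)\subset U_{n+m}$, so words with letters in $B$ lie in $U$. By Lemma 2.2 and (1.4), $z\in V_{q-1}$ and $S(n)\in B_n$.

For $0\ne f=x^nr\in\mathcal C_n$ put $o(f)=nq/(q-1)+\operatorname{ord}_ur$. By Lemma 2.2, for large $d$,

$$|f_d|=\text{const}\cdot|\pi|^{o(f)q^{d-g}}.\tag{2.6}$$

Let $\mathfrak m$ be the ideal of $V$ spanned by the homogeneous elements with $o(f)>0$. These have limit zero.

2.7. *Lemma.* $V=k[z]\oplus\mathfrak m$.

A nonzero $f\in V_n$ converges, so $o(f)\ge0$. Suppose $o(f)=0$. Then $q-1$ divides $n$, because $\operatorname{ord}_ur\in\mathbf Z[1/p]$. Since $o(z)=0$, the quotient $f/z^{n/(q-1)}$ is an element of $\mathbf F$ of order 0. Subtracting its constant term gives the lemma.

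## 3. Lambda operations on words.

An element $b\in B_n$ lies in $\delta V_n$ exactly when $[b]\in\mathcal C_n$. Now $[b^p]=[b]^p$ and $\mathbf F$ is perfect. So $b\mapsto b^p$ induces an injection $B_n/\delta V_n\to B_{pn}/\delta V_{pn}$. It preserves linear independence because $k$ is perfect.

By induction on $n$, choose sets $\mathfrak B_n\subset B_n$ that give bases of $B_n/\delta V_n$ and satisfy $\mathfrak B_n^p\subset\mathfrak B_{pn}$. If $q-1\nmid n$, then $S(n)\notin\delta V_n$, since $\zeta(n)\ne0$ while $V_n\subset\mathfrak m$. As $S(pn)=S(n)^p$, we can arrange that

$$S(n)\in\mathfrak B_n\quad\text{whenever }q-1\nmid n.\tag{3.1}$$

The *alphabet* is $\mathfrak B=\bigcup\mathfrak B_n$. It has $\ell_n=\dim B_n-\dim V_n$ letters of weight $n$. Order it by weight, and within each weight so that $b\mapsto b^p$ is increasing.

3.2. *Lemma.* A word of length $r$ with letters in $B$ is a $V$-linear combination of $\mathfrak B$-words of length at most $r$. The $\mathfrak B$-words are linearly independent over $\mathcal C$. In particular they form a basis of $U$ over $V$.

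For the first statement it suffices to show the following. If $b\in B$ and $\alpha$ is a $\mathfrak B$-word of length $r$, then $\Sigma(b\alpha)$ is a $V$-combination of $\mathfrak B$-words of length at most $r+1$. This is clear for $b\in\mathfrak B$. For $b=\delta f$, with $f\in V$ of positive weight, summation by parts gives

$$\Sigma(\delta f\cdot\alpha)=f\alpha-\Sigma(\sigma f\cdot b_1\cdot\alpha'),$$

where $b_1$ is the first letter of $\alpha$. The last term is absent if $\alpha$ is empty. Since $\sigma f\cdot b_1\in B$, induction on $r$ applies.

Now suppose $\sum c_\alpha\alpha=0$ is a nontrivial relation over $\mathcal C$. By Lemma 2.4 we may take it homogeneous, so that its nonzero coefficients are invertible. Choose it with the maximal length $r$ as small as possible, and then with as few words of length $r$ as possible. Clearly $r\ge1$. Normalize so that $c_\beta=1$ for one word $\beta$ of length $r$.

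Apply $\delta$, using $\delta(c\alpha)=\delta c\cdot\alpha+\sigma c\cdot b_1\alpha'$. The word $\beta$ disappears, so the new relation is trivial. Thus the coefficients of all words of length $r$ are constants, and the coefficient of $\beta'$ gives

$$\delta c_{\beta'}+b=0.$$

Here $b$ is a nontrivial $k$-combination of the letters of some $\mathfrak B_n$, and $c_{\beta'}\in\mathcal C_n$. The germ $c_{\beta'}+[b]$ is constant and of weight $n>0$, hence zero. So $b\in\delta V_n$, a contradiction.

For a $\mathfrak B$-word $\alpha=[b_1,\dots,b_r]$, let $\lambda_n(\alpha)_d$ be the $n$-th elementary symmetric function of the terms of the sum (1.1). The corresponding power sums are the Adams operators $\mathbf f_n(\alpha)=[b_1^n,\dots,b_r^n]$. In characteristic $p$,

$$\mathbf f_p(\alpha)=\alpha^p,\qquad\lambda_n(\mathbf f_p\alpha)=\lambda_n(\alpha)^p.\tag{3.3}$$

A *Lyndon word* is a nonempty word that is lexicographically smaller than all its proper nonempty suffixes. Let $*$ denote concatenation. Each word factors uniquely as $\gamma=\beta_1^{*r_1}*\dots*\beta_l^{*r_l}$ with Lyndon words $\beta_1>\dots>\beta_l$. Radford's theorem [15, Theorem 6.1] says that the shuffle product of these factors, divided by $r_1!\cdots r_l!$, is $\gamma$ plus an integer combination of lexicographically smaller words.

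3.4. *Lemma.* Let $\gamma$ be a $\mathfrak B$-word factored in this way, and write $r_j=\sum_ia_{ij}p^i$ with $0\le a_{ij}<p$. Then

$$\prod_{i,j}\lambda_{p^i}(\beta_j)^{a_{ij}}=c\gamma+(\text{smaller}),\qquad c\in\mathbf F_p^\times.$$

Here (smaller) is a $k$-combination of lexicographically smaller rearrangements of $\gamma$ plus a $V$-combination of shorter $\mathfrak B$-words.

First treat the terms of the letters as indeterminates over $\mathbf Z$, and allow monomials in the letters as new letters. The longest part of a product of words is their shuffle product. By Newton's formulas, $n!\lambda_n(\beta)$ is $\beta^n$ plus a combination of products of fewer than $n$ words $\mathbf f_i(\beta)$. So $\lambda_n(\beta)$ is a combination of words whose longest part is the $n$-th shuffle power of $\beta$ divided by $n!$. Its coefficients are integers, being coefficients of monomials in an elementary symmetric function.

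By Radford's theorem the product in the lemma has leading word $\gamma$, with coefficient

$$c=\prod_j\Bigl(r_j!\Big/\prod_i(p^i!)^{a_{ij}}\Bigr).$$

This is prime to $p$. Now specialize, and apply Lemma 3.2 to the shorter words.

The operator $\mathbf f_p$ maps $\mathfrak B$-words to $\mathfrak B$-words, and $\mathbf f_p\alpha$ is Lyndon exactly when $\alpha$ is. Call a Lyndon $\mathfrak B$-word *elementary* if it is not $\mathbf f_p$ of a $\mathfrak B$-word. Let $\mathcal E$ be the set of these.

3.5. *Proposition.* The $\lambda_{p^i}(\alpha)$, $\alpha\in\mathcal E$, $i\ge0$, generate $U$ over $V$ and are algebraically independent over $\mathcal C$. The same holds for the words $\alpha^{*p^i}$.

Each Lyndon word is uniquely of the form $\mathbf f_p^j\alpha$ with $\alpha\in\mathcal E$. Take a monomial in the $\lambda_{p^i}(\alpha)$, expand its exponents in base $p$, and use (3.3). This identifies the monomials bijectively with the products in Lemma 3.4. They are therefore triangular, with invertible diagonal, with respect to the basis of Lemma 3.2.

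The word $\beta^{*p^i}$ is the leading word of $\lambda_{p^i}(\beta)$. Replacing a factor of a shuffle by a smaller word of the same length makes the result smaller. So Lemma 3.4 also holds with $\beta^{*p^i}$ in place of $\lambda_{p^i}(\beta)$. So does the second formula of (3.3), and the same argument applies.

## 4. Polynomial generators for $\mathcal Z$.

4.1. *Theorem.*

(i) The number $\zeta(q-1)$ and the numbers $\lambda_{p^i}(\alpha)_\infty$, $\alpha\in\mathcal E$, $i\ge0$, are free polynomial generators of $\mathcal Z$ over $k$. One may replace $\lambda_{p^i}(\alpha)$ by $\alpha^{*p^i}$ throughout.

(ii) $\mathcal Z=\bigoplus\mathcal Z_n$. The products $\zeta(q-1)^a\gamma_\infty$, with $a\ge0$ and $\gamma$ a $\mathfrak B$-word, form a basis, and

$$\sum_n\dim\mathcal Z_n\,t^n=\frac1{(1-t^{q-1})\bigl(1-\sum_n\ell_nt^n\bigr)}.\tag{4.2}$$

(iii) The $k$-linear relations among multizeta values are spanned by those with coefficients in $H$. The $H$-algebra generated by the multizeta values is polynomial.

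Proof. Generation follows from Lemmas 1.3 and 2.7 and Proposition 3.5. For independence we use the analogue of Nishioka's theorem due to Fernandes [6], in the following form.

> Let $f=(f_1,\dots,f_n)$ be a column of series in $H[[u]]$, convergent near 0, with $f(u^q)=\Phi(u)f(u)$ and $\Phi\in GL_n(H(u))$. Let $a\in k$, $0<|a|<1$, lie in the disc of convergence, and suppose that no $a^{q^i}$ is a pole of $\Phi$ or $\Phi^{-1}$. Then $\operatorname{trdeg}_kk(f(a))=\operatorname{trdeg}_{k(u)}k(u)(f)$.

Fix $N\ge q-1$, and let $\nu$ be the number of $\lambda_{p^i}(\alpha)$ of weight at most $N$. Let $E$ be the field generated over $k$ by $\mathcal Z_1,\dots,\mathcal Z_N$. It is generated by $\nu+1$ of the listed numbers, so it suffices to prove $\operatorname{trdeg}_kE\ge\nu+1$.

Put $\rho^{[i]}=\rho(u)\rho(u^q)\cdots\rho(u^{q^{i-1}})$, with $\rho^{[0]}=1$. For $|s|\le N$ define

$$T_s(u)=\sum_{d_1>\dots>d_r\ge0}(\rho^{[d_1]})^{s_1}\cdots(\rho^{[d_r]})^{s_r}\in H[[u]],\qquad T_\emptyset=1.$$

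These series converge near 0. Cutting the sum $(M_s)_\infty$ at a large index $d$ gives

$$(M_s)_\infty=\sum_{s=s'*s''}x_d^{|s'|}\,T_{s'}(u_d)\,(M_{s''})_d.\tag{4.3}$$

This system is triangular, and $x_d$ and $(M_{s''})_d$ lie in $K$. So $E=k(T_s(u_d):|s|\le N)$ for each large $d$.

If $s^-$ is $s$ without its last entry, then

$$T_s=\rho^{|s|}\sigma T_s+\rho^{|s^-|}\sigma T_{s^-}.$$

Hence the $T_s$ and the $\sigma T_s$ span the same space $\mathcal M$ over $F_0$. As $H_u/\mathbf F_q(u)$ is finite separable, $\sigma$ carries a basis of this extension to a basis. So $\mathcal M$ is finite-dimensional over $H(u)$, and is spanned over $H(u)$ by $\sigma\mathcal M$. An $H(u)$-basis of $\mathcal M$ consisting of power series therefore satisfies a system of the kind above. For large $d$ the point $u_d$ is admissible, and the values of this basis at $u_d$ generate $E$. Consequently

$$\operatorname{trdeg}_kE=\operatorname{trdeg}_{k(u)}k(u)(T_s:|s|\le N).\tag{4.4}$$

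Let $L$ be the perfect closure of the field of convergent Laurent series generated by $\mathbf C_\infty$, $F$ and the $T_s$. Evaluation at the $u_d$ makes $L$ a field of germs with values in $\mathbf C_\infty$. Write $z=x^{q-1}r$ with $r\in\mathbf F$. For $s=(q-1)$, formula (4.3) reads $\zeta(q-1)=x^{q-1}(r+T_{(q-1)})$. So $x^{q-1}\in L$, and $L[x]$ is a finite $L$-algebra. By (4.3) and induction it contains $U_1,\dots,U_N$.

By Proposition 3.5, the germs $u$, $x$ and the $\nu$ generators are algebraically independent over $k$. They take values in $k$, so they remain independent over $\mathbf C_\infty$. The domain they generate embeds in one of the finitely many residue fields of $L[x]$, and these are algebraic over $L$. Thus $\operatorname{trdeg}_{\mathbf C_\infty}L\ge\nu+2$, and the right side of (4.4) is at least $\nu+1$. This proves (i).

By (i) and Lemma 2.7, the kernel of the limit map $U\to\mathcal Z$ is the homogeneous ideal $\mathfrak mU$. Now (ii) follows from Lemma 3.2.

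For (iii), let $\operatorname{Aut}(k/H)$ act termwise on sequences. It fixes $x$ and the truncated multizeta values. It acts on $\mathbf F$ through the coefficients, preserving $\operatorname{ord}_u$. So it preserves $V$, $\mathfrak m$ and $\mathfrak mU$, and hence the space of relations. That space is therefore defined over the perfect closure of $H$.

This perfect closure is obtained by adjoining the $p$-power roots of $\pi$, so it is linearly disjoint from $K_\infty$ over $H$. The multizeta values lie in $K_\infty$, so their relations are defined over $H$. Finally, lift a homogeneous basis of the indecomposables of the $H$-algebra. The lifts generate it, and they are free because they become so over $k$. This completes the proof.

4.5. *Corollary.* Every nonzero multizeta value is transcendental over $K$. If a quotient of two nonzero multizeta values is algebraic, then their weights are equal and the quotient lies in $H$. In class number one it lies in $K$.

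This is immediate from (ii) and (iii). The last assertion contains the conjecture from [12] mentioned in the introduction.

4.6. *Corollary.* Consider the indices $s$ with no entry divisible by $q-1$. The values $\zeta(s)$ are linearly independent over $k[\zeta(q-1)]$. As $s$ runs through the Lyndon indices of this kind with some entry prime to $p$, and $i\ge0$, the values $\zeta(s^{*p^i})$ and $\zeta(q-1)$ are algebraically independent.

By (3.1) these values are limits of $\mathfrak B$-words, so (ii) and (i) apply. The next statement shows that the alphabet is thin but infinite. Let $\deg\rho$ be the number of zeros of $\rho$ on $Y_k$, with multiplicity.

4.7. *Proposition.* We have $\ell_n\le1+n\deg\rho/(q-1)$, and $\ell_n\ne0$ for infinitely many $n$. In particular $\mathcal Z$ has infinite transcendence degree.

Expand an element of $B$ in the basis of Lemma 3.2 and take the coefficient of the empty word. This shows $B=xV[x]$. If $x^mr\in V_m$ and $\delta(x^mr)=x^mr'$, then

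$$\rho^m\sigma r=r+r'.$$

By induction on $m$ we have $r'\in F$. Since $\sigma\mathbf F=\mathbf F$ and $\sigma F=F^q$, the element $\sigma r$ would be less inseparable over $F$ than $r$ if $r\notin F$. The equation excludes this, so $r\in F$.

Let $D_n$ be the least upper bound of the polar divisors of all such $r$ with $m\le n$. It also bounds the poles of $x^{-m}B_m$ for $m\le n$. The equation gives $\sigma^*D_n\le D_n+n\,(\text{zeros of }\rho)$. As $\deg\sigma^*D_n=q\deg D_n$, we get $\deg D_n\le n\deg\rho/(q-1)$. This proves the inequality.

Since $\ell_{pn}\ge\ell_n$, it remains to find one letter. For $q>2$ take $S(1)$. Let $q=2$, and suppose that $B=\delta V$. The bound on $D_n$ shows that the supremum $O$ of $o(b)/n$, over $0\ne b\in B_n$, is finite. It is positive because $x\in B_1$.

Given such a $b$, the limits of $[xb],[zb]\in V_{n+1}$ lie on one line, by Lemma 2.7. So some nonzero combination $f$ of these two elements lies in $\mathfrak m$. By (2.6), $o(f)=o(\delta f)\ge o(b)$. Then $x\,\sigma f\in B_{n+2}$ has $o(x\,\sigma f)\ge2o(b)$. Applying this to high powers of $b$ gives $O\ge2O$, a contradiction.

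4.8. *Remark.* For $A=\mathbf F_q[\theta]$ the ring $V$ contains $z$ and $w=(\theta-\theta^q)xz$, because $\sigma w=x^q$. Substituting $V=k[z,w]$ and $B=xk[z,x]$ in (4.2) gives $(1-t^q)/(1-t-\dots-t^q)$, the series established in [3, 9]. For $g>0$ I have no closed formula for the $\ell_n$, and I do not know whether (4.2) is a rational function. Nor does the theorem decide whether $\zeta(s)$ can vanish when some entry of $s$ is divisible by $q-1$.

**Acknowledgement.** The use of $\lambda$-operations on Lyndon words, and the reduction to elementary words by Adams operators, are due to Hazewinkel [8]. Formula (3.3) takes the place of his plethysm argument. Lemma 2.2 is in the line of Anderson's solitons [1] and Thakur's shtuka functions [17]. The independence argument in Lemma 3.2 is the usual one for nested sums, going back to Karr [10]. Mahler's method was brought to periods in positive characteristic by Denis [5]. In genus zero, Theorem 4.1 is preceded by [2, 3, 9] and most closely by Lai [11], and Corollary 4.6 by Mishiba [14].
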